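\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{question}[thm]{Question}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Hamb}{\overline{\operatorname{Ham}}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sR}{\mathsf{R}}

\title{Symplectic four-manifolds and the topological\\ dynamics of their boundaries}
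\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The helicity of the characteristic flow on the boundary of a domain in $\R^4$ is twice the volume of the domain. Answering a question of Arnold for flows without rest points, Edtmair and Seyfaddini proved that helicity is invariant under volume-preserving topological conjugacy. We prove that the entire symplectic geometry near the boundary is invariant.

Every homeomorphism between closed hypersurfaces of symplectic four-manifolds which respects orientations, characteristics and transverse area extends to a symplectic homeomorphism of neighborhoods. Moreover, the open symplectic ends cut out by the two hypersurfaces are smoothly symplectomorphic. In particular, the interior of a star-shaped domain in $\R^4$ is determined, up to symplectomorphism, by the volume-preserving topological conjugacy class of its Reeb flow.

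The main tool is a way of smoothing area-preserving homeomorphisms which respects composition up to an error that is small in Hofer's metric. We construct it by mean curvature flow.
\end{abstract}

\tableofcontents

\section{Introduction}

A volume-preserving flow without rest points on a closed three-manifold can always be realized on an energy level in a symplectic four-manifold. By Gotay's theorem \cite{Got}, the smooth conjugacy class of the flow determines a neighborhood of this level. This article is about what the \emph{topological} conjugacy class determines.

\subsection{From helicity to symplectic geometry}

Let $\mu$ be a volume form on a closed three-manifold $Y$, and let $X$ be a vector field such that $\omega=\iota_X\mu$ has a primitive $\alpha$. Its helicity is $\mathcal H(\omega)=\int_Y\alpha\wedge\omega$. Call two volume-preserving flows \emph{topologically conjugate} if a homeomorphism preserving volume and orientation intertwines them. Arnold \cite{Arn} asked whether topologically conjugate flows have equal helicity. Edtmair and Seyfaddini \cite{ES} proved that they do, provided there are no rest points.

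Now let $W\subset(\R^4,\Omega_0)$ be a compact domain with smooth boundary. A \emph{boundary flow} of $W$ is given by a vector field $X$ and a positive volume form $\mu$ on $\partial W$ with $\iota_X\mu=\Omega_0|_{\partial W}$. If $W$ is star-shaped, meaning that $\partial W$ is transverse to the radial vector field, one can take the Reeb flow and the contact volume. By Stokes' theorem the helicity of a boundary flow is $2\operatorname{vol}(W)$. So in this setting Arnold's question concerns a single symplectic invariant of $W$, and it is natural to ask it for all of them at once.

\begin{question}\label{q:main}
Does the topological conjugacy class of a boundary flow determine the interior of the domain as a symplectic manifold?
\end{question}

Here is a first version of our answer. The general statement, Theorem~\ref{thm:main}, applies to every volume-preserving flow without rest points on a closed three-manifold.

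\begin{thm}\label{thm:star}
Let $W\subset\R^4$ be a star-shaped domain, and let $W'\subset\R^4$ be any compact domain with smooth boundary. If $W$ and $W'$ have topologically conjugate boundary flows, then their interiors are symplectomorphic.
\end{thm}

The conjugacy is only assumed to be a homeomorphism, while the symplectomorphism is smooth. There is no convexity, genericity or dynamical hypothesis.

\subsection{Context and historical background}

Before \cite{ES}, the topological invariance of helicity was known in special cases, by work of Gambaudo--Ghys \cite{GG} and M\"uller--Spaeth \cite{MuS}. The proof in \cite{ES} smooths the conjugacy at the price of inserting a plug, and then shows that the Calabi invariant of the plug vanishes. This last step uses the extension of the Calabi homomorphism to homeomorphisms \cite{CHMSS}, which grew out of the Floer-theoretic solution of the simplicity conjecture \cite{CHS}. Vanishing of the Calabi invariant is not enough for Question~\ref{q:main}: a plug can preserve the volume and still change the symplectic capacities.

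There are two related lines of research, and both go in the direction opposite to ours. The first asks what the interior of a domain knows about its boundary. It often knows the action spectrum \cite{CFHW}, but it need not know the characteristic flow \cite{EH,Cie}. The second concerns symplectic homeomorphisms, that is, homeomorphisms which are locally uniform limits of symplectic embeddings. If such a map takes one smooth hypersurface to another, then it preserves the characteristic foliation, by Opshtein \cite{Ops}; see also \cite{HLS}. In dimension four it also preserves the transverse area, by Buhovsky--Opshtein \cite{BO}. We show that, apart from orientations, these are the only constraints.

Our results cannot be reduced to Gotay's theorem, since topological equivalence does not imply smooth equivalence. For a classical example, take a Liouville number $a$ and a continuous, non-Lipschitz function $v$ on the circle for which $v(x+a)-v(x)$ is smooth. The torus map $(x,y)\mapsto(x+a,\,y+v(x+a)-v(x))$ is conjugate to a translation by an area-preserving homeomorphism. Its iterates have unbounded derivatives, so its suspension is not smoothly orbit equivalent to that of the translation.

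\subsection{Hamiltonian structures and their ends}\label{sec:hamstr}

A \emph{Hamiltonian structure} on an oriented three-manifold $Y$ is a closed, nowhere vanishing $2$-form $\omega$. In suitable oriented local coordinates $(t,x)\in\R\times\R^2$, called flow boxes, $\omega$ is the standard area form $\omega_0$ of $\R^2$. The $t$-lines form the oriented \emph{characteristic foliation}.

Following \cite{ES}, a \emph{homeomorphism of Hamiltonian structures} is an orientation-preserving homeomorphism which, in flow boxes, locally has the form
\begin{equation}\label{eq:homeo}
(t,x)\mapsto(*,\gamma(x)),\qquad\text{with $\gamma$ preserving area and orientation.}
\end{equation}
It is \emph{transversely smooth} where $\gamma$ is smooth. A topological conjugacy between flows without rest points is a homeomorphism of the Hamiltonian structures $\iota_X\mu$. Indeed, in flow boxes with $X=\partial_t$ it reads $(t,x)\mapsto(t+a(x),\gamma(x))$, and Fubini's theorem shows that $\gamma$ preserves area.

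Suppose that $Y$ is closed, and choose a $1$-form $\lambda$ which is positive on the characteristics. The \emph{collar} of $(Y,\omega)$ is the symplectic manifold
\begin{equation}\label{eq:collar}
N=(-\varepsilon,\varepsilon)\times Y,\qquad \Omega=\omega+d(r\lambda),
\end{equation}
where $r$ is the first coordinate and $\varepsilon$ is small. Every closed oriented hypersurface in a symplectic four-manifold has a neighborhood of this form. We call $\{r<0\}$ the \emph{inner side}.

The \emph{symplectic end} of $(Y,\omega)$ is the germ of the open manifold $\{r<0\}$ as $r\to0$. Thus two ends are symplectomorphic if the hypersurfaces have neighborhoods whose inner sides are related by a symplectomorphism under which $r\to0$ corresponds to $r'\to0$. A \emph{filling} of $(Y,\omega)$ is a compact symplectic four-manifold with oriented boundary $Y$ whose symplectic form restricts to $\omega$.

\subsection{A natural smoothing of area-preserving homeomorphisms}

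Fix an open square in $\R^2$, as large as we please. A \emph{union of discs} $\Sigma$ is a finite union of open round discs whose closures are disjoint and lie in the square. We write $\Ham(\Sigma)\subset\Hamb(\Sigma)$ for the groups of compactly supported area-preserving diffeomorphisms and homeomorphisms. Every element of the first group is Hamiltonian.

A \emph{smoothing} of $\theta\in\Hamb(\Sigma)$ is a smooth path $(\theta^s)_{0<s\le s_0}$ in $\Ham(\Sigma)$, supported in a fixed compact set, which converges uniformly to $\theta$ as $s\to0$. The germs at $s=0$ of all smoothings form a group $\cP(\Sigma)$.

A smoothing is \emph{null} if $\theta^s=\varphi^1_{H^s}$ for a smooth family of time-dependent Hamiltonians $H^s$, supported in a fixed compact subset of $\Sigma$, such that
\[
\|H^s\|_\infty\to0\qquad\text{and}\qquad \max_{0\le t\le1}\|\varphi^t_{H^s}-\id\|_\infty\to0 .
\]
The null smoothings form a normal subgroup $\cN(\Sigma)$. Two smoothings of the same homeomorphism usually differ modulo $\cN(\Sigma)$; for instance, their Calabi invariants are unrelated. The next theorem makes a coherent choice.

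\begin{thm}\label{thm:smoothing}
There are group homomorphisms
\[
\sR_\Sigma:\Hamb(\Sigma)\longrightarrow\cP(\Sigma)/\cN(\Sigma),
\]
one for each union of discs $\Sigma$, with the following properties.
\begin{enumerate}
\item The class $\sR_\Sigma(\theta)$ consists of smoothings of $\theta$.
\item If $\theta$ is smooth, then $\sR_\Sigma(\theta)$ is the class of the constant path.
\item For every smooth area- and orientation-preserving embedding $P:\Sigma'\to\Sigma$, we have $\sR_\Sigma\circ P_*=P_*\circ\sR_{\Sigma'}$.
\end{enumerate}
\end{thm}

Consequently, if an equation with smooth coefficients can be solved in $\Hamb(\Sigma)$, then it can be solved in $\Ham(\Sigma)$ up to an error that is arbitrarily small in Hofer's metric.

\subsection{Main result: topological invariance of the symplectic end}

A smooth family of symplectic embeddings $F_s$ into $(M',\Omega')$ is an \emph{exact isotopy} if the closed $1$-forms $\Omega'(\partial_sF_s,dF_s\,\cdot)$ are exact.

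\begin{thm}\label{thm:main}
Let $Y\subset M$ and $Y'\subset M'$ be closed, connected, oriented, smooth hypersurfaces of symplectic four-manifolds. Let $f:(Y,\omega)\to(Y',\omega')$ be a homeomorphism of the induced Hamiltonian structures.
\begin{enumerate}
\item \emph{Extension:} The map $f$ extends to a homeomorphism $F:U\to U'$ between open neighborhoods of $Y$ and $Y'$, preserving the inner sides, which is the uniform limit as $s\to0$ of an exact isotopy of symplectic embeddings $F_s:U\to M'$.
\item \emph{Ends:} The symplectic ends of $(Y,\omega)$ and $(Y',\omega')$ are symplectomorphic.
\item \emph{Fillings:} The interior of every filling of $(Y',\omega')$ is symplectomorphic to the interior of a filling of $(Y,\omega)$.
\end{enumerate}
\end{thm}

The hypersurfaces need not be exact, stable or of contact type.

\begin{rem}
\begin{enumerate}
\item The hypersurfaces $F_s(Y)$ carry exactly the smooth structure $\omega$. So if a Hamiltonian structure occurs on a hypersurface of $M'$, then every homeomorphic one occurs on a hypersurface arbitrarily close to it.
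\item Theorems~\ref{thm:smoothing} and~\ref{thm:main} use no holomorphic curves, and they give new proofs of two known results. The invariance of helicity \cite{ES} is deduced in Remark~\ref{rem:helicity}. Composing $\sR_\Sigma$ with the Calabi invariant gives a non-trivial homomorphism from $\Hamb(\Sigma)$ to an abelian group, namely germs of functions of $s$ modulo $o(1)$. This recovers the non-simplicity theorem of \cite{CHS}.
\item We do not claim that the symplectomorphisms of ends and interiors extend continuously to the boundary, or that $F$ extends over a filling. We do not treat flows with rest points.
\end{enumerate}
\end{rem}

\noindent\textbf{Structure of the paper.}
Section~\ref{sec:prelim} collects the background that we quote. Section~\ref{sec:mcf} shows that the mean curvature flow of area-preserving maps does not increase Hofer lengths, and establishes estimates that are independent of the derivatives of the initial map. Theorem~\ref{thm:smoothing} is proved in Section~\ref{sec:natural}. Section~\ref{sec:slides} encodes a homeomorphism of Hamiltonian structures as an equation in $\Hamb(\Sigma)$. In Section~\ref{sec:extension} we smooth this equation to obtain the extension $F$. Section~\ref{sec:ends} treats ends and fillings and proves Theorem~\ref{thm:star}.

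\medskip
\noindent\textbf{Convention:} Hamiltonian vector fields are defined by $\iota_{X_H}\omega=dH$. We write $\osc=\max-\min$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Area-preserving homeomorphisms}

We use the classical approximation theorem for area-preserving homeomorphisms, in the form stated in \cite[Proposition 2.2]{ES}.

\begin{prop}\label{prop:approx}
Let $\gamma$ be an area-preserving homeomorphism between surfaces with area forms, and fix a distance $d$ on the target. Let $\epsilon\ge0$ be a continuous function on the source such that $\gamma$ is smooth near $\epsilon^{-1}(0)$. Then there is an area-preserving diffeomorphism $\tilde\gamma$ between the same surfaces with $d(\gamma(x),\tilde\gamma(x))\le\epsilon(x)$ for all $x$.
\end{prop}

\begin{lem}\label{lem:relative}
Let $\gamma$ be an area-preserving homeomorphism from an open disc $D$ onto a surface, smooth near a closed subset $E$ of $D$. Let $D'\Subset D$ be a smaller disc. Then there is $\theta\in\Hamb(D)$ such that $\gamma\circ\theta^{-1}$ is smooth near $E\cup\overline{D'}$.
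\end{lem}

\begin{proof}
Choose a closed neighborhood $E'$ of $E$ inside the smooth locus of $\gamma$, and a disc $D''$ with $D'\Subset D''\Subset D$. Apply Proposition~\ref{prop:approx} to $\gamma:D''\to\gamma(D'')$, with $\epsilon$ the distance to $E'\cup\partial D''$. The result extends by $\gamma$ to a homeomorphism $\tilde\gamma:D\to\gamma(D)$, which is smooth on $D''$ and equals $\gamma$ on $E'$. Take $\theta=\tilde\gamma^{-1}\gamma$.
\end{proof}

\begin{lem}\label{lem:exists}
Every $\theta\in\Hamb(\Sigma)$ has a smoothing.
\end{lem}

\begin{proof}
We may assume that $\Sigma$ is one disc. By Proposition~\ref{prop:approx}, $\theta$ is a uniform limit of maps $\theta_n\in\Ham(\Sigma)$ supported in a fixed concentric subdisc. Conjugating $\psi_n=\theta_{n+1}\theta_n^{-1}$ by homotheties shrinks its support to diameter less than $1/n$ without increasing its displacement. It can then be joined to the identity inside a disc of that diameter. This gives paths from $\theta_n$ to $\theta_{n+1}$ whose $C^0$ diameters tend to zero, and we concatenate them.
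\end{proof}

\subsection{Hypersurfaces and fillings}

We quote three further results.

\begin{prop}[Gotay \cite{Got}]\label{prop:gotay}
A diffeomorphism between closed oriented hypersurfaces of symplectic four-manifolds which preserves the orientations and the induced $2$-forms extends to a symplectomorphism of neighborhoods, preserving the inner sides.
\end{prop}

\begin{prop}[{\cite[Lemma 6.15]{ES}}]\label{prop:transverse}
A transversely smooth homeomorphism between closed smooth Hamiltonian structures is isotopic to a diffeomorphism of Hamiltonian structures, through homeomorphisms which all induce the same map on leaves.
\end{prop}

\begin{prop}[{Gromov, McDuff; \cite[Theorem 9.4.2]{MS}}]\label{prop:GM}
Let $M$ be a connected symplectic four-manifold with no symplectic sphere of square $-1$, and let $K\subset M$ be compact. Suppose that $\psi:M\setminus K\to\R^4\setminus V$ is a symplectomorphism identifying the ends of $M$ and $\R^4$, where $V$ is compact and star-shaped. Then for every neighborhood $U$ of $K$ there is a symplectomorphism $M\to\R^4$ which equals $\psi$ outside $U$.
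\end{prop}

\section{Mean curvature flow and Hofer's metric}\label{sec:mcf}

\subsection{The flow}

Let our square be $(0,\ell)^2$, and put $\T=\R^2/\ell\Z^2$. Let $\cG$ be the group of diffeomorphisms of $\R^2$ generated by $\ell\Z^2$-periodic Hamiltonians. It contains each $\Ham(\Sigma)$, by periodic extension.

For $\phi\in\cG$, the displacement $u=\phi-\id$ is periodic and has mean zero. Hence every smooth path $\phi_\tau$ in $\cG$ is Hamiltonian, and we can write
\[
\partial_\tau\phi=D\phi\cdot X_k .
\]
The periodic function $k$, defined up to a constant, will be called the \emph{velocity} of the path. The usual generating Hamiltonian is $k\circ\phi^{-1}$. If $\phi_\tau$ and $\psi_\tau$ have velocities $k$ and $k'$, then $\phi_\tau\psi_\tau$ has velocity $k\circ\psi+k'$.

Identify $\R^2$ with $\mathbb C$, so that $X_k=-2ik_{\bar z}$. Preservation of area reads
\begin{equation}\label{eq:area}
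|\phi_z|^2-|\phi_{\bar z}|^2=1 .
\end{equation}
Thus $\phi_z$ never vanishes. Since $\cG$ is connected, $\arg\phi_z$ has a smooth periodic branch $\rho(\phi)$, which we also consider up to a constant. In the chain rule
\[
(\phi\psi)_z=(\phi_z\circ\psi)\,\psi_z+(\phi_{\bar z}\circ\psi)\,\overline{\psi_{\bar z}},
\]
the second term is smaller in modulus than the first. Therefore
\begin{equation}\label{eq:quasi}
\osc\big(\rho(\phi\psi)-\rho(\phi)\circ\psi-\rho(\psi)\big)\le\pi .
\end{equation}
This is the familiar inequality behind Ruelle's rotation number \cite{Rue,GG}. What matters for us is that the bound does not depend on $\phi$ and $\psi$.

The graph of $\phi$ has induced metric $g=I+D\phi^TD\phi$. If $\nu^{\pm1}$ are the singular values of $D\phi$, then $g$ has eigenvalues $1+\nu^{\pm2}$, and so $\tr g^{-1}=1$. Put $\beta=\phi_{\bar z}/\phi_z$. In complex notation,
\[
g^{ij}\partial_i\partial_j=2\partial_z\partial_{\bar z}-\beta\,\partial_z^2-\bar\beta\,\partial_{\bar z}^2 .
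\]
We write $A$ for the second fundamental form of the graph, and we set
\[
\cL=\partial_t-g^{ij}\partial_i\partial_j,\qquad
\eta=\frac1{|\phi_z|}=\frac2{\nu+\nu^{-1}},\qquad \zeta=1-\eta\in[0,1).
\]
For a family of graphs, mean curvature flow is the equation $\cL\phi=0$. Along such a flow, $\cL$ is the heat operator of the moving surface, written in the coordinates of the first factor.

\begin{thm}[{Wang \cite[Theorem A and \S\S2--3]{Wang}; see also \cite{Smo}}]\label{thm:wang}
For every $\phi\in\cG$, the mean curvature flow of its graph in $\T\times\T$ exists smoothly for all $t\ge0$, and consists of graphs of area-preserving diffeomorphisms $R_t\phi$. Along the flow,
\begin{equation}\label{eq:wang}
\cL\eta\ge\tfrac23\,\eta|A|^2,\qquad \cL|A|^2\le-2|\nabla A|^2+c|A|^4,
\end{equation}
where $c$ is a universal constant.
\end{thm}

We lift $R_t\phi$ to $\R^2$ continuously in $t$. Since the system $\cL\phi=0$ is strictly parabolic, $R_t\phi$ is smooth jointly in $t\ge0$ and in any parameters on which $\phi$ depends smoothly.

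The next lemma is the usual statement that Lagrangian mean curvature flow is generated by the Lagrangian angle.

\begin{lem}\label{lem:angle}
The path $R_t\phi$ lies in $\cG$ and has velocity $-\rho(R_t\phi)$.
\end{lem}

\begin{proof}
For a map $\phi$ along the flow, put $a=\phi_z$ and $b=\phi_{\bar z}$. Since $2i\rho=\log a-\log\bar a$,
\[
D\phi\cdot X_{-\rho}=2i(a\rho_{\bar z}-b\rho_z)
=a_{\bar z}-\beta a_z+\big(b\,\overline{a_{\bar z}}-a\,\overline{a_z}\big)/\bar a .
\]
Differentiating \eqref{eq:area} in $\bar z$ and using $b_z=a_{\bar z}$ shows that the last term is $a_{\bar z}-\bar\beta b_{\bar z}$. Hence $D\phi\cdot X_{-\rho}=g^{ij}\partial_i\partial_j\phi$.
\end{proof}

\subsection{A comparison principle}

\begin{lem}\label{lem:duhamel}
Let $(w_\sigma)_{0\le\sigma\le s}$ be a smooth path in $\cG$ with velocity $-\rho(w_\sigma)+e_\sigma$. Then the path $\sigma\mapsto R_{s-\sigma}w_\sigma$, which joins $R_sw_0$ to $w_s$, has velocity of oscillation at most $\osc e_\sigma$.
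\end{lem}

\begin{proof}
Consider $\phi=R_{t-\sigma}w_\sigma$ for $t\ge\sigma$. Its velocity in $t$ is $-\rho$, where $\rho=\rho(\phi)$. Let $k$ be its velocity in $\sigma$. Equality of the mixed partial derivatives of $\phi$ gives
\[
\partial_tk=-\partial_\sigma\rho+d\rho(X_k),
\]
up to a function of $(t,\sigma)$ which we absorb into $k$. Differentiating the identity $\partial_\sigma\phi=\phi_zX_k+\phi_{\bar z}\overline{X_k}$ in $z$ gives
\[
\partial_\sigma\rho=\operatorname{Im}\frac{\partial_\sigma\phi_z}{\phi_z}
=d\rho(X_k)-2k_{z\bar z}+2\operatorname{Re}(\beta k_{zz}).
\]
Thus $\cL k=0$. By the maximum principle on $\T$, $\osc k$ is non-increasing in $t$. On the diagonal $t=\sigma$ we have $\phi=w_\sigma$, so the velocity of $w_\sigma$ is $k-\rho$. Hence $k=e_\sigma$ there, up to a constant.
\end{proof}

\subsection{Estimates}

\begin{lem}\label{lem:estimates}
Let $\phi_t=\id+u_t$ be a solution of the flow, and let $B$ be the closed disc with center $p$ and radius $d$.
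\begin{enumerate}
\item[(a)] If $\cL w\le0$ and $0\le w\le M$, then $w(t,p)\le\sup_Bw(0,\cdot)+2Mt/d^2$.
\item[(b)] We have $|u_t|^2+4t\zeta\le\|u_0\|_\infty^2$ everywhere.
\item[(c)] There are universal constants $\epsilon_0,c_0>0$ such that, if $\zeta\le\epsilon_0^2$ on $[t_0,t]\times B$, then
\[
|D^2\phi_t(p)|^2\le c_0\Big(d^{-2}+\min\Big\{(t-t_0)^{-1},\ \sup_B|D^2\phi_{t_0}|^2\Big\}\Big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) Since $\tr g^{-1}=1$, the function $|x-p|^2+2t$ is annihilated by $\cL$. Compare $w$ on $B$ with $\sup_Bw(0,\cdot)+M(|x-p|^2+2t)/d^2$.

(b) Write $D\phi=OS$, with $O$ a rotation and $S$ positive symmetric. Then $Sg^{-1}=\frac\eta2I$, so $\tr(g^{-1}D\phi)\le\eta$. Since $\cL u=0$ and $Du^TDu=g-D\phi-D\phi^T$,
\[
\cL|u|^2=-2\tr(g^{-1}Du^TDu)=-4+4\tr(g^{-1}D\phi)\le-4\zeta .
\]
By \eqref{eq:wang} we have $\cL\zeta\le0$. Hence $\cL(|u|^2+4t\zeta)\le0$, and the maximum principle applies.

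(c) We use the method of interior estimates of Ecker--Huisken \cite{EcH}. The function $\zeta$ is the composition of the Gauss map with a smooth function on the Grassmannian of oriented Lagrangian planes, and this function is non-negative. A non-negative smooth function $h$ on a closed manifold satisfies $|dh|^2\le\mathrm{const}\cdot h$. So, after increasing $c$, we have $|\nabla\zeta|^2\le c\zeta|A|^2$.

Put $G=(\epsilon_0+\zeta)|A|^2$. Where $\zeta\le\epsilon_0^2\le\frac12$, the inequalities \eqref{eq:wang} give
\begin{align*}
\cL G&\le-2\epsilon_0|\nabla A|^2+2c\epsilon_0|A|^4-\tfrac13|A|^4+4|A|\,|\nabla A|\,|\nabla\zeta|\\
&\le(4c\epsilon_0-\tfrac13)|A|^4 .
\end{align*}
For small $\epsilon_0$ this implies $\cL G\le-G^2$. On the other hand,
\[
\overline G=a(t)+\frac{28\,d^2}{(d^2-|x-p|^2)^2}
\]
satisfies $\cL\overline G\ge-\overline G^2$ when $a$ is a non-negative constant or $a(t)=(t-t_0)^{-1}$. It blows up on $\partial B$. Comparison bounds $G(t,p)$ in both of the stated ways. Finally, $D\phi$ is bounded where $\zeta\le\frac12$, so $|A|$ and $|D^2\phi|$ are comparable there.
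\end{proof}

\section{The natural smoothing}\label{sec:natural}

In this section we prove Theorem~\ref{thm:smoothing}. The flow does not preserve supports, so we first enlarge the class of smoothings. All families are smooth in their parameters and are considered for small $s>0$.

\subsection{Admissible families}

\begin{definition}
A family $\phi^s\in\cG$, possibly depending on further parameters, is \emph{admissible with limit} $\theta\in\Hamb(\Sigma)$ if the following hold as $s\to0$, uniformly in the further parameters:
\begin{enumerate}
\item $\phi^s\to\theta$ uniformly;
\item for some compact $K\subset\Sigma$ containing $\operatorname{supp}\theta$, the derivatives $D^2\phi^s$ stay bounded on each compact subset of $\T\setminus K$.
\end{enumerate}
We write $\phi^s\sim\psi^s$ if the two families are the ends of an admissible family $(\phi^{s,\tau})_{0\le\tau\le1}$ whose velocity in $\tau$ has oscillation tending uniformly to zero.
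\end{definition}

By interpolation, an admissible family tends to the identity in $C^1$ on compact subsets of $\T\setminus K$. Smoothings are admissible, and so are products of admissible families. The relation $\sim$ is an equivalence relation which is compatible with products.

\begin{lem}\label{lem:admissible}
If $\phi^s$ is admissible with limit $\theta$, then so is $R_t\phi^s$, uniformly in $t\in[0,s]$.
\end{lem}

\begin{proof}
Write $v=\theta-\id$ and $u_t=R_t\phi^s-\id$. For each $p$, the function $w=|u_t-v(p)|^2$ satisfies $\cL w\le0$, and it is bounded independently of $p$ and $s$. Apply Lemma~\ref{lem:estimates}(a), and let first $s$ and then $d$ tend to zero. This gives $u_t\to v$ uniformly.

Next apply Lemma~\ref{lem:estimates}(a) to $w=\zeta$, with $M=1$. It shows that $\zeta\to0$ on compact subsets of $\T\setminus K$, uniformly for $t\le s$. Lemma~\ref{lem:estimates}(c), with $t_0=0$, then bounds the second derivatives.
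\end{proof}

\begin{lem}\label{lem:cutoff}
\begin{enumerate}
\item[(a)] If $\phi^s$ is admissible and tends to $\id$ in $C^1(\T)$, then $\phi^s\sim\id$.
\item[(b)] Every admissible family $\phi^s$ is equivalent to a smoothing with the same limit.
\item[(c)] If $\theta^s$ is a smoothing and $\theta^s\sim\id$, then $\theta^s$ is null.
\end{enumerate}
Thus admissible families modulo $\sim$ are identified with $\cP(\Sigma)/\cN(\Sigma)$.
\end{lem}

\begin{proof}
We use generating functions. For $\phi=\id+u$ put $m=\id+u/2$. Along a path with velocity $k$, direct differentiation gives
\begin{equation}\label{eq:gf}
\partial_\tau\big(\omega_0(u,dm)\big)=d\big(k+\omega_0(u,\partial_\tau m)\big).
\end{equation}
Hence the $1$-form $\omega_0(u,dm)$ is exact on $\T$ for every $\phi\in\cG$. On a region where $\phi$ is $C^1$ close to the identity, $m$ is invertible, and we write a primitive as $S\circ m$. Then $u=X_S\circ m$. Conversely, each $C^2$ small function $S$ generates the area-preserving map
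\[
y-\tfrac12X_S(y)\longmapsto y+\tfrac12X_S(y).
\]
By \eqref{eq:gf}, the velocity of a path of such maps is
\begin{equation}\label{eq:HJ}
k=(\partial_\tau S)\circ m+\mathrm{const}.
\end{equation}
Local $C^2$ bounds on $\phi$ correspond to local $C^3$ bounds on $S$. We normalize $S$ to vanish at a fixed point $p_0\in\T\setminus\overline\Sigma$.

(a) Here $S$ is defined on all of $\T$ and tends to zero in $C^2$. Use the maps generated by $\tau S$.

(b) Choose unions of closed discs, concentric with those of $\Sigma$, such that
\[
K\Subset K_1\Subset K_2\Subset K_3\subset\Sigma .
\]
For small $s$, the function $S$ is defined near the connected set $\T\setminus\operatorname{int}K_1$. There it tends to zero in $C^2$ and is bounded in $C^3$. Choose $\chi:\T\to[0,1]$ equal to $1$ near $K_2$ and supported in $K_3$.

For $0\le a\le1$, let $T_a\phi$ equal $\phi$ on $K_2$, and let it be generated by $(1-a+a\chi)S$ elsewhere. The two definitions agree near $\partial K_2$. This is an area-preserving local diffeomorphism with periodic displacement, hence a diffeomorphism. By \eqref{eq:HJ}, its velocity in $a$ is a periodic function bounded by $\sup|S|$. So $\phi^s\sim T_1\phi^s$, and $T_1\phi^s$ is supported in $K_3$.

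(c) Let $\phi^{s,\tau}$ realize $\id\sim\theta^s$, with velocity $k$. Enlarge $K$ so that it contains the supports of all the $\theta^s$, and apply $T_1$ to this family. At $\tau=0$ and $\tau=1$ we have $S=0$, so the endpoints do not change.

Our normalization gives $(\partial_\tau S)\circ m=k-k(m^{-1}p_0)$. The velocity of the new path equals $k-k(m^{-1}p_0)$ on $K_2$, and elsewhere it is given by $\chi\,\partial_\tau S$ through \eqref{eq:HJ}. It is therefore supported in $K_3$ and bounded by $\osc k$. The new path also tends uniformly to the identity. So $\theta^s$ is null.
\end{proof}

\subsection{Multiplicativity and the disappearance of small maps}

The following two facts are the heart of the construction.

\begin{prop}\label{prop:mult}
If $\phi^s$ and $\psi^s$ are admissible, then $R_s(\phi^s\psi^s)\sim(R_s\phi^s)(R_s\psi^s)$.
\end{prop}

\begin{proof}
Put $w_\sigma=(R_\sigma\phi^s)(R_\sigma\psi^s)$. By Lemma~\ref{lem:angle} and \eqref{eq:quasi}, its velocity is $-\rho(w_\sigma)+e_\sigma$ with $\osc e_\sigma\le\pi$. The path $\tau\mapsto R_{s-\tau s}w_{\tau s}$ joins the two families. It is admissible by Lemma~\ref{lem:admissible}, and its velocity has oscillation at most $\pi s$ by Lemma~\ref{lem:duhamel}.
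\end{proof}

\begin{prop}\label{prop:small}
If $\delta^s$ is admissible and $\|\delta^s-\id\|_\infty\le2s$, then $R_s\delta^s\sim\id$.
\end{prop}

\begin{proof}
Write $R_t\delta^s=\id+u_t$. By Lemma~\ref{lem:estimates}(b), we have $|u_t|\le2s$, and $\zeta\le2s$ for $t\in[s/2,s]$. Lemma~\ref{lem:estimates}(c) then gives $\|D^2u_s\|_\infty=O(s^{-1/2})$. By interpolation,
\[
\|Du_s\|_\infty^2\le\mathrm{const}\cdot\|u_s\|_\infty\|D^2u_s\|_\infty=O(s^{1/2}).
\]
Now apply Lemmas~\ref{lem:admissible} and~\ref{lem:cutoff}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smoothing}]
Call a smoothing of $\theta$ \emph{fast} if $\|\theta^s-\theta\|_\infty\le s$. Any finite collection of smoothings can be made fast by a common reparametrization. Using Lemmas~\ref{lem:exists}, \ref{lem:admissible} and~\ref{lem:cutoff}, we define
\[
\sR_\Sigma(\theta)=[R_s\theta^s],\qquad\text{where $\theta^s$ is a fast smoothing of $\theta$.}
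\]
Property 1 follows from Lemma~\ref{lem:admissible}.

\emph{Step 1 (independence of the choice).} Another fast smoothing of $\theta$ has the form $\delta^s\theta^s$ with $\|\delta^s-\id\|_\infty\le2s$. Propositions~\ref{prop:mult} and~\ref{prop:small} give $R_s(\delta^s\theta^s)\sim R_s\theta^s$.

\emph{Step 2 (homomorphism).} Given $\theta_1$ and $\theta_2$, choose smoothings such that $\theta_1^s$, $\theta_2^s$ and $\theta_1^s\theta_2^s$ are all fast. Then apply Proposition~\ref{prop:mult}.

\emph{Step 3 (smooth maps).} If $\theta$ is smooth, the constant path is fast. The path $\tau\mapsto R_{\tau s}\theta$ is admissible, and its velocity $-s\rho(R_{\tau s}\theta)$ has oscillation $O(s)$. So $R_s\theta\sim\theta$.

\emph{Step 4 (naturality).} Naturality for inclusions holds by construction. By Step 2 we may therefore assume that $\Sigma'$ is one disc. Choose $\theta^s$ such that both $\theta^s$ and $P_*\theta^s$ are fast, and choose a smoothing $\hat\theta^s\sim R_s\theta^s$ in $\Sigma'$. Take a closed disc in $\Sigma'$ containing the supports of $\theta^s$ and $\hat\theta^s$, as well as the compact set that appears in this equivalence. The restriction of $P$ to that disc extends to a compactly supported Hamiltonian diffeomorphism $\tilde P$ of the square, by the disc theorem and Moser's argument.

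Put $w_\sigma=\tilde P(R_\sigma\theta^s)\tilde P^{-1}$. By \eqref{eq:quasi}, its velocity is $-\rho(w_\sigma)+e_\sigma$ with
\[
\osc e_\sigma\le2\pi+\osc\rho(\tilde P)+\osc\rho(\tilde P^{-1}).
\]
This bound is independent of $s$. As in Proposition~\ref{prop:mult}, we conclude that
\[
R_s(P_*\theta^s)\sim\tilde P(R_s\theta^s)\tilde P^{-1}\sim P_*\hat\theta^s .\qedhere
\]
\end{proof}

\section{Smoothing a homeomorphism by slides}\label{sec:slides}

We now turn a homeomorphism of Hamiltonian structures into an equation in $\Hamb(\Sigma)$. The idea of smoothing it in one flow box at a time, leaving a cancelling pair of plugs at the ends of each box, is due to Edtmair and Seyfaddini \cite[\S6.2]{ES}. They need only the Calabi invariant of the resulting plug. We need the exact word, and we need each step to extend to a four-dimensional collar of fixed size.

\subsection{Regluing along a wall}

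Let $(Y,\omega)$ be closed. Choose a union of discs $\Sigma$, an embedded flow box $(-1,1)\times\Sigma\subset Y$, and a union $C\subset\Sigma$ of closed concentric subdiscs, such that every forward and every backward half-leaf meets $\{0\}\times C$. To find these, cover $Y$ by finitely many compact flow boxes. In each box in turn, choose finitely many small transverse discs whose interiors meet all of its leaves, disjoint from one another and from the discs chosen earlier. Then enlarge the discs slightly and thicken them; compare \cite[Lemma 6.6]{ES}.

After shrinking the flow box slightly, we may choose $\lambda=dt$ on it. In the collar \eqref{eq:collar} we then have $\Omega=dr\wedge dt+\omega_0$ over the flow box. For compact $K\subset\Sigma$, define the \emph{wall}
\[
\Pi(K)=\{(r,t,x)\in N: t=0,\ x\in K\}.
\]

Let $Q\in\Hamb(\Sigma)$. We define $N_Q$ by cutting $N$ along the wall and regluing by $Q$. Precisely, $N_Q$ has the same underlying set as $N$, and the same charts off $\Pi(\operatorname{supp}Q)$. Near the wall we use the \emph{wall chart}
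\[
(r,t,x)\longmapsto\begin{cases}(r,t,x)&t\le0,\\ (r,t,Q(x))&t>0.\end{cases}
\]
Put $Y_Q=\{r=0\}\subset N_Q$. Its transition maps have the form \eqref{eq:homeo}, so it is a $C^0$ Hamiltonian structure in the sense of \cite{ES}. If $Q$ is smooth, then $N_Q$ is a smooth symplectic manifold and $Y_Q$ is a smooth hypersurface.

\subsection{Tubes and slides}

Let $C_\delta$ be the closed $\delta$-neighborhood of $C$, where $\delta$ is small enough that $C_\delta\subset\Sigma$. For $x\in C$, follow the leaf from $(0,x)$ to its first return to $\{0\}\times C$. For some $\delta>0$, depending on $x$, the interior of this segment misses $\{0\}\times C_\delta$.

Thickening the segment gives a round disc $D$ centered at $x$, a smooth area- and orientation-preserving embedding $P:\overline D\to\Sigma$, and a \emph{tube} $\iota:[0,2]\times\overline D\to Y$. This is an immersion with $\iota^*\omega=\omega_0$ which satisfies:
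\begin{enumerate}
\item[(T1)] $\iota(t,y)=(t,y)$ for $t\le\frac12$, and $\iota(t,y)=(t-2,P(y))$ for $t\ge\frac32$;
\item[(T2)] $\iota$ is injective on $(0,2]\times\overline D$;
\item[(T3)] $\overline D\cup P(\overline D)\subset\operatorname{int}C_\delta$, while $\iota((0,2)\times\overline D)$ misses $\{0\}\times C_\delta$.
\end{enumerate}

After shrinking $D$, the tube extends to a symplectic immersion
\[
\hat\iota:\big([-\varepsilon',\varepsilon']\times[0,2]\times\overline D,\ dr\wedge dt+\omega_0\big)\longrightarrow N
\]
which equals $\id\times\iota$ near both ends and satisfies the analogues of (T2) and (T3) for the wall $\Pi(C_\delta)$. Indeed, $(\id\times\iota)^*\Omega$ differs from the standard form by $d\big(r(\iota^*\lambda-dt)\big)$, and the linear interpolation between the two forms is symplectic for small $r$. The primitive vanishes for $r=0$ and near the ends, so Moser's isotopy is stationary there. The ratio $(r\circ\hat\iota)/r$ lies between two positive constants.

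For each tube choose a smaller concentric disc $D'\Subset D$. The open sets $\iota((0,2)\times D')$ cover $Y\setminus(\{0\}\times C)$. Select finitely many tubes, with data $(\iota_i,D_i,D_i',P_i,\delta_i)$ for $1\le i\le n$, such that these sets cover the compact set
\[
B=Y\setminus\big((-\tfrac14,\tfrac14)\times\Sigma\big).
\]
We number the tubes so that
\begin{equation}\label{eq:order}
\delta_1\le\delta_2\le\dots\le\delta_n .
\end{equation}
With this order, the interior of a tube never crosses the ends of an earlier one.

Given arbitrary elements $\theta_i\in\Hamb(D_i)$, define
\begin{equation}\label{eq:word}
Q_0=\id,\qquad Q_i=\theta_i\circ Q_{i-1}\circ\big((P_i)_*\theta_i\big)^{-1}\in\Hamb(\Sigma).
\end{equation}
By (T3) and \eqref{eq:order}, $Q_i$ is supported in $C_{\delta_i}$. The $i$-th \emph{slide} is the bijection $\Theta_i:N_{Q_{i-1}}\to N_{Q_i}$ given by
\[
\Theta_i\big(\hat\iota_i(r,t,y)\big)=\hat\iota_i\big(r,t,\theta_i(y)\big)\qquad\text{for }0<t\le2,
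\]
and by the identity elsewhere.

\begin{lem}\label{lem:slide}
There are $\varepsilon_1,c_1>0$, independent of the $\theta_i$, such that $\Theta=\Theta_n\circ\dots\circ\Theta_1$ is a topological embedding of $\{|r|<\varepsilon_1\}\subset N$ into $N_{Q_n}$. It preserves the sign of $r$ and satisfies $|r\circ\Theta|\le c_1|r|$. Each $\Theta_i$ restricts to a homeomorphism of Hamiltonian structures $Y_{Q_{i-1}}\to Y_{Q_i}$. If all the $\theta_i$ are smooth, then $\Theta$ is a smooth symplectic embedding.
\end{lem}

\begin{proof}
Off $\Pi(C_{\delta_i})$, both $N_{Q_{i-1}}$ and $N_{Q_i}$ coincide with $N$. There $\Theta_i$ is $\id\times\theta_i$ in the coordinates of the tube. It is the identity near the sides of the tube, and for small $|r|$ we stay away from the faces $r=\pm\varepsilon'$.

Near $\Pi(C_{\delta_i})$, only the two ends of the tube are present, by (T3). Put $b=(P_i)_*\theta_i$. The slide acts by $b$ below the wall and by $\theta_i$ above it. Since $\theta_iQ_{i-1}=Q_ib$, it reads $(r,t,x)\mapsto(r,t,b(x))$ in the wall charts.

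Finally, $\Theta_i$ preserves the first coordinate of the tube, so it changes $r$ by a positive factor which is bounded independently of $\theta_i$. All the assertions follow.
\end{proof}

\subsection{Choosing the slides}

\begin{prop}\label{prop:slides}
Let $f:(Y,\omega)\to(Y',\omega')$ be a homeomorphism of smooth Hamiltonian structures. Then the $\theta_i\in\Hamb(D_i)$ can be chosen so that $Q=Q_n$ is smooth and $f\circ\Theta^{-1}:Y_Q\to Y'$ is transversely smooth.
\end{prop}

\begin{proof}
Put $f_0=f$ and $f_i=f_{i-1}\circ\Theta_i^{-1}:Y_{Q_i}\to Y'$. We choose the $\theta_i$ inductively so that $f_i$ is transversely smooth near the compact set
\[
B_i=B\cap\bigcup_{j\le i}\iota_j\big([0,2]\times\overline{D_j'}\big).
\]
Here $B_0$ is empty, and smoothness refers to the original charts of $Y$.

The open tube $T_i=\iota_i((0,2)\times D_i)$ misses the wall over $\operatorname{supp}Q_{i-1}$, so it is a flow box of $Y_{Q_{i-1}}$. The leaf space of the open set $f_{i-1}(T_i)\subset Y'$ is a smooth surface with an area form, with charts given by small smooth transversals. The map $f_{i-1}$ induces an area-preserving homeomorphism $\gamma$ from $D_i$ onto this surface. It is transversely smooth near $\iota_i(t,y)$ exactly when $\gamma$ is smooth near $y$.

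Let $E$ be the set of $y\in D_i$ such that $\iota_i(t,y)\in B_{i-1}$ for some $t$. Such a $t$ lies in $[\frac14,\frac74]$, so $E$ is closed in $D_i$. By induction $\gamma$ is smooth near $E$. Lemma~\ref{lem:relative} provides $\theta_i$ such that $\gamma\theta_i^{-1}$ is smooth near $E\cup\overline{D_i'}$. This is the map induced by $f_i$ on $T_i$. Near points of $B\setminus T_i$ we have $f_i=f_{i-1}$. This completes the induction.

Thus $f_n$ is transversely smooth near $B_n=B$. In the wall chart $(-1,1)\times\Sigma$, it induces a map $\gamma$ from $\Sigma$ to a smooth leaf space as above. Transverse smoothness at $t=-\frac12$ says that $\gamma$ is smooth. At $t=\frac12$ it says that $\gamma Q^{-1}$ is smooth. Both maps preserve area, so they are diffeomorphisms. Hence $Q$ is smooth, and $f_n$ is transversely smooth in the wall chart too.
\end{proof}

\section{Extension to a symplectic homeomorphism}\label{sec:extension}

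\subsection{Motions along the leaves}

We first dispose of homeomorphisms that only move points along characteristics. This step is soft.

\begin{lem}\label{lem:leafwise}
Let $N$ be the collar of a closed Hamiltonian structure $(Y,\omega)$. Let $h$ be a homeomorphism of $Y$ which is isotopic to the identity through homeomorphisms preserving every leaf. Then there is a Hamiltonian isotopy $(\Psi_\tau)_{\tau\ge0}$ of $N$, supported in a fixed compact set, which converges uniformly as $\tau\to\infty$ to a homeomorphism $\Psi$ that extends $h$ and preserves both sides of $Y$.
\end{lem}

\begin{proof}
Let $\varphi^t$ be the flow of $X=-X_r|_Y$, which directs the characteristics. A leaf meets a flow box in countably many segments, so a path inside a leaf locally stays in one segment. Following the isotopy, we obtain a continuous function $a$ with $h(y)=\varphi^{a(y)}(y)$. For each $y$, the function $t\mapsto t+a(\varphi^ty)$ is locally injective and at bounded distance from the identity. It is therefore strictly increasing.

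The average $\bar a=\frac1\epsilon\int_0^\epsilon a\circ\varphi^t\,dt$ thus satisfies
\[
1+X\bar a=(\epsilon+a\circ\varphi^\epsilon-a)/\epsilon>0 .
\]
This inequality persists if $a$ is replaced in the integral by a close smooth approximation. So there are smooth functions $a_k$ with $1+Xa_k>0$, where $a_0=0$ and $\|a_k-a\|_\infty\le2^{-k}$ for $k\ge1$.

For $\tau\in[k,k+1]$, let $a_\tau$ move monotonically along the segment from $a_k$ to $a_{k+1}$, resting near the endpoints. The maps $h_\tau(y)=\varphi^{a_\tau(y)}(y)$ are diffeomorphisms. They are generated by $b_\tau X$, where $b_\tau=(\partial_\tau a_\tau)\circ h_\tau^{-1}$, and we have $\int_0^\infty\|b_\tau\|_\infty\,d\tau<\infty$.

Fix $\kappa\in C_c^\infty(-1,1)$ with $\kappa(r)=r$ near $0$. Let $\Psi_\tau$ be generated by
\[
H_\tau(r,y)=-b_\tau(y)\,d_k\,\kappa(r/d_k),\qquad\tau\in[k,k+1],
\]
for a decreasing sequence $d_k\in(0,\varepsilon)$. Then $\Psi_\tau|_Y=h_\tau$, and
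\[
\|X_{H_\tau}\|_\infty\le\mathrm{const}\cdot\big(\|b_\tau\|_\infty+d_k\|db_\tau\|_\infty\big).
\]
Choose the $d_k$ inductively, so small that $d_k\|db_\tau\|_\infty\le2^{-k}$ on $[k,k+1]$ and, for $k\geq 1$,
\[
\Psi_k(\{|r|\ge1/k\})\subset\{|r|>d_k\}.
\]
The first condition gives uniform convergence to a map $\Psi$ with $\Psi|_Y=h$. The second gives $\Psi=\Psi_k$ on $\{|r|\ge1/k\}$. So $\Psi$ preserves the sides and is injective. Being the identity outside a compact set, it is a homeomorphism.
\end{proof}

\subsection{Proof of the Extension property}

Take $\theta_i$, $Q$ and $\Theta$ from Proposition~\ref{prop:slides}.

\emph{Step 1 (smoothing the equation).} Let $\theta_i^s$ be a smoothing in the class $\sR_{D_i}(\theta_i)$. Define $Q_i^s$, $\Theta_i^s$ and $\Theta^s$ from these maps as in Section~\ref{sec:slides}, and put $Q^s=Q_n^s$. By Lemma~\ref{lem:slide}, the maps
\[
\Theta^s:\{|r|<\varepsilon_1\}\longrightarrow N_{Q^s}
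\]
are symplectic embeddings of a fixed collar of $Y$.

Since $\sR$ is a natural homomorphism, \eqref{eq:word} shows that $Q^s$ represents $\sR_\Sigma(Q)$. Since $Q$ is smooth, so does the constant path. Hence $Q^{-1}Q^s$ is null. This is the only place where Theorem~\ref{thm:smoothing} is used.

\emph{Step 2 (removing the error).} We obtain Hamiltonian isotopies $\psi^{s,t}$ from $\id$ to $Q^{-1}Q^s$, which we parametrize to be stationary outside $-\frac12\le t\le-\frac14$. They tend uniformly to $\id$, and their compactly supported velocities $k^{s,t}$ tend uniformly to $0$. Define
\[
G_s(r,t,x)=\big(r+k^{s,t}(x),\ t,\ \psi^{s,t}(x)\big)\qquad\text{for }-1<t\le0,\ x\in\Sigma,
\]
and let $G_s$ be the identity elsewhere. The pullback of $\omega_0$ is $\omega_0+dt\wedge dk$, and the pullback of $dr\wedge dt$ is $dr\wedge dt+dk\wedge dt$. So $G_s$ is symplectic. In the wall charts of $N_{Q^s}$ and $N_Q$, it equals $\id\times(Q^{-1}Q^s)$ near $t=0$. For small $s$, it is therefore a symplectic embedding of $\{|r|<\varepsilon/2\}\subset N_{Q^s}$ into $N_Q$.

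After decreasing $\varepsilon_1$, we have symplectic embeddings
\[
J_s=G_s\circ\Theta^s:\{|r|<\varepsilon_1\}\longrightarrow N_Q .
\]
Set $\theta_i^0=\theta_i$ and $G_0=\id$. For each $i$, the manifolds $N_{Q_i^s}$ are glued from the same two pieces, by a map which is continuous in $s\ge0$ and smooth for $s>0$. The local formulas for $\Theta_i^s$ and $G_s$ have the same regularity. Hence $J_s$ is smooth in $s>0$, and after a further shrinking of the collar it converges uniformly to $\Theta$.

\emph{Step 3 (exactness).} The open sets $Z_i=N\setminus\Pi(C_{\delta_i})$ carry a symplectic structure independent of $s$, and $Z_1\supset\dots\supset Z_n$. The slide $\Theta_i^s$ preserves $Z_i$. Near $Y$ it is an exact isotopy of $Z_i$: a primitive is the compactly supported velocity of $\theta_i^s$, viewed as a function on the tube and extended by zero.

If $\Theta^s(p)\in Z_n$, then backward induction shows that $\Theta_{i-1}^s\cdots\Theta_1^s(p)\in Z_i$ for every $i$. Let $K\subset\Sigma$ be a union of closed concentric discs containing $C_{\delta_n}$ and the supports of the $\psi^{s,t}$. Put $V=\{-\frac12\le t\le0,\ x\in K\}$. Outside $V$, the map $G_s$ is the identity. So on $(\Theta^s)^{-1}(N_{Q^s}\setminus V)$, the closed form $\Omega(\partial_sJ_s,dJ_s\,\cdot)$ is a sum of pullbacks of exact forms.

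This open set contains the complement in $Y$ of finitely many disjoint closed balls, so it carries the whole first homology of the collar. Therefore $J_s$ is an exact isotopy.

\emph{Step 4 (conclusion).} By Propositions~\ref{prop:slides} and~\ref{prop:transverse}, we can write
\[
f\circ\Theta^{-1}=h\circ j .
\]
Here $j:Y_Q\to Y'$ is a diffeomorphism of Hamiltonian structures, and $h$ is a homeomorphism of $Y'$ as in Lemma~\ref{lem:leafwise}. Let $\hat j$ be the extension of $j$ given by Proposition~\ref{prop:gotay}, and let $\Psi_\tau\to\Psi$ be given by Lemma~\ref{lem:leafwise}. On a sufficiently thin collar $U$ of $Y$, put
\[
F_s=\Psi_{1/s}\circ\hat j\circ J_s,\qquad F=\Psi\circ\hat j\circ\Theta .
\]
Then $F_s$ is an exact isotopy which converges uniformly to $F$. The map $F$ is an open embedding that preserves the sides, and $F|_Y=h\circ j\circ\Theta=f$. This proves part 1 of Theorem~\ref{thm:main}.\qed

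\begin{rem}\label{rem:helicity}
The invariance of helicity follows at once. Suppose that $\omega'$ is exact, and write $\Omega'=d\Lambda$ on the collar of $Y'$. Then $\omega$ is exact, and $\mathcal H(\omega)=\int_{F_s(Y)}\Lambda\wedge\Omega'$. Given $\delta>0$ and small $s$, the embedded hypersurface $F_s(Y)$ lies in $\{|r'|<\delta\}$ and is homologous there to $Y'$. By Stokes' theorem,
\[
|\mathcal H(\omega)-\mathcal H(\omega')|\le\int_{\{|r'|<\delta\}}\Omega'\wedge\Omega',
\]
and the right-hand side tends to zero with $\delta$.
\end{rem}

\section{Ends and fillings}\label{sec:ends}

\subsection{Completion of the proof of Theorem~\ref{thm:main}}

We pass from the isotopy $F_s$ to a single smooth map by an exhaustion argument, of the kind used in \cite{PV}. Choose $a>0$ such that $F$, and $F_s$ for small $s$, map $[-a,0]\times Y$ into the collar of $Y'$.

\emph{Ends.} Choose $b_0>0$ such that $r'\circ F_s<-b_0$ on $\{-a\}\times Y$ for all small $s$. We then choose positive sequences $a_k,b_k,s_k$, for $k\ge1$, decreasing to zero and such that, with $A_k=[-a,-a_k]\times Y$,
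\begin{align}
r'\circ F_s&<-b_k&&\text{on $A_k$, for all $s\le s_k$,}\label{eq:inside}\\
r'\circ F_{s_k}&>-b_{k-1}&&\text{on $\{-a_k\}\times Y$.}\label{eq:outside}
\end{align}
To do so, first choose $a_k$ and then $b_k$ so that these inequalities hold for $F$. This is possible because $F$ maps $Y$ to $Y'$ and preserves the inner side. Then take $s_k$ small.

By exactness and \eqref{eq:inside}, the isotopy $F_s|_{A_k}$, for $s_{k+1}\le s\le s_k$, is induced by an ambient Hamiltonian isotopy with compact support in $\{r'<-b_k\}$. This gives a symplectomorphism $\Phi_k$ with such a support and with $\Phi_k\circ F_{s_{k+1}}=F_{s_k}$ on $A_k$. The embeddings
\[
\Phi_1\circ\dots\circ\Phi_{k-1}\circ F_{s_k}\big|_{A_k}
\]
extend one another. Together they define a symplectic embedding
\[
E:[-a,0)\times Y\longrightarrow\{r'<0\}.
\]

It remains to check that $E$ identifies the ends. On $\{-a\}\times Y$ we have $r'\circ E<-b_0$. By \eqref{eq:outside}, the set $F_{s_k}(\{-a_k\}\times Y)$ misses the supports of $\Phi_1,\dots,\Phi_{k-1}$, so $r'\circ E>-b_{k-1}$ on $\{-a_k\}\times Y$. Thus the connected set $\{-b_0\le r'\le-b_{k-1}\}$ meets $E(A_k)$ and misses its boundary. It is therefore contained in $E(A_k)$. In particular, the image of $E$ contains $\{-b_0\le r'<0\}$, and there $r'\to0$ forces $r\to0$.

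Conversely, the connected set $E(\{r>-a_k\})$ is disjoint from $E(A_k)$, hence from $\{r'=-b_{k-1}\}$. It accumulates on $E(\{-a_k\}\times Y)$, so it lies in $\{r'>-b_{k-1}\}$. Thus $r\to0$ forces $r'\to0$. This proves part 2.

\emph{Fillings.} Let $W'$ be a filling of $(Y',\omega')$. Attach a half-collar $(-a',0]\times Y$ to $\operatorname{int}W'$ along $(-a',0)\times Y$ by means of $E$, where $a'$ is small. Since $E$ identifies the ends, the result is a compact Hausdorff symplectic manifold. Its boundary is $(Y,\omega)$ and its interior is $\operatorname{int}W'$. This proves part 3.\qed

\subsection{Proof of Theorem~\ref{thm:star}}

As explained in Section~\ref{sec:hamstr}, the conjugacy is a homeomorphism of Hamiltonian structures $\partial W\to\partial W'$. By Theorem~\ref{thm:main}, there is a filling $W''$ of $\partial W$ whose interior is symplectomorphic to that of $W'$. Use Proposition~\ref{prop:gotay} to form the symplectic manifold
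\[
M=W''\cup_{\partial W}\big(\R^4\setminus\operatorname{int}W\big).
\]
Outside a compact subset of $\operatorname{int}W''$, it is identified with $\R^4\setminus(1-\epsilon)W$ for some small $\epsilon>0$. It deformation retracts onto $W''$, on whose interior the symplectic form is exact. So $M$ contains no symplectic sphere.

Proposition~\ref{prop:GM} now gives a symplectomorphism $M\to\R^4$ which is the identity on $\R^4\setminus\operatorname{int}W$. It maps $\operatorname{int}W''\cong\operatorname{int}W'$ onto $\operatorname{int}W$.\qed

\end{document}
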